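\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{example}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{\bf Witt traces and the essential dimension of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that over a field of characteristic $p>0$ the essential dimension of the symmetric group $S_n$ is at most $n-2-\lfloor\log_{2p}n\rfloor$, for all $n\ge\max(5,2p)$. Thus, in every positive characteristic, the number of parameters that a Tschirnhaus transformation can remove from the general polynomial of degree $n$ tends to infinity with $n$. The constructions known so far remove at most four. The bound is realized by a generic polynomial defined over $\F_p$. We obtain it by finding a generator of the general extension of degree $n$ whose Teichm\"uller representative has trace divisible by a high power of $p$.
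\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Reducing the number of parameters in a polynomial equation by a change of unknown is one of the oldest problems of algebra. The best known example is the quintic. Hermite showed that a Tschirnhaus transformation brings the general complex quintic to the form $T^5+aT^3+bT+b$, and Klein proved that one parameter is not enough (see \cite{BR,K}). For the general polynomial of degree $n$ over a field $k$, the smallest possible number of parameters is the \emph{essential dimension} $\ed_k(S_n)$, introduced by Buhler and Reichstein \cite{BR}. For $n\ge5$ one has
\[
\lfloor n/2\rfloor\ \le\ \ed_k(S_n)\ \le\ n-3,
\]
where the lower bound assumes that $k$ does not have characteristic $2$ \cite{BR,BF}. The upper bound comes from the fractional linear transformations of the unknown. Over $\C$ it is attained for $n=5,6$ and, by a theorem of Duncan \cite{D}, for $n=7$. It is widely expected to be attained for all $n\ge5$, at least in characteristic $0$ (see \cite{ER}).

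Edens and Reichstein \cite{ER} discovered that in prime characteristic there are infinitely many $n$ with $\ed_k(S_n)\le n-4$. To our knowledge, no better upper bound has been obtained for any $n$ or any field. This leaves a basic question open: is the difference $n-\ed_k(S_n)$ bounded? We answer it negatively for every field of positive characteristic.

Fix a prime $p$. We write $W$ for the functor of $p$-typical Witt vectors, and $[x]=(x,0,0,\ldots)$ for the Teichm\"uller representative of $x$.

\begin{Def}\label{def:traceless}
Let $L$ be an \'etale algebra of degree $n$ over a field $K$ of characteristic $p$. Let $x\in L$, and let $x_1,\ldots,x_n$ be its images under the $n$ homomorphisms of $K$-algebras $L\to\overline K$. We call $x$ \emph{$j$-traceless} if the first $j$ components of the Witt vector
\[
[x_1]+\cdots+[x_n]\in W(\overline K)
\]
are zero.
\end{Def}

Let $T^n+a_1T^{n-1}+\cdots+a_n$ be the characteristic polynomial of $x$. The $j$ equations of Definition~\ref{def:traceless} express $a_1,a_p,\ldots,a_{p^{j-1}}$ in terms of the other coefficients. For instance, if $p=2$ then $x$ is $3$-traceless if and only if $a_1=a_2=a_4=0$.

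For $j\ge2$ put
\begin{equation}\label{eq:N}
N_j:=2+\sum_{i=1}^{j-1}2^{i-1}p^i .
\end{equation}
Thus $N_2=p+2$ and $N_3=2p^2+p+2$. In Section~\ref{sec:traceless} we show that over a perfect field these $j$ equations can be solved by linear algebra.

\begin{Thm}\label{thm:A}
Let $K$ be a perfect field of characteristic $p$, let $j\ge2$, and let $P\in K[T]$ be a monic separable polynomial of degree $n\ge N_j$. Denote by $t$ the class of $T$ in $K[T]/(P)$. There is a nonzero polynomial $g\in K[T]$ of degree at most $N_j-2$ such that $g(t)/P'(t)$ is $j$-traceless.
\end{Thm}

A $p$-th power of a $j$-traceless element is again $j$-traceless. This lets us return from the perfect closure to the original field, and leads to the main theorem.

\begin{Thm}\label{thm:B}
Let $j\ge2$ and $n\ge\max(5,N_j)$.
\begin{itemize}
\item[(i)] Every \'etale algebra of degree $n$ over an infinite field of characteristic $p$ is generated by a $j$-traceless element.
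\item[(ii)] The group $S_n$ has a generic polynomial over $\F_p$ with at most $n-j-1$ parameters.
\item[(iii)] For every field $k$ of characteristic $p$ we have $\ed_k(S_n)\le n-j-1$.
\end{itemize}
\end{Thm}

The shape of the generic polynomial is described in Theorem~\ref{thm:precise}. Choosing $j$ in terms of $n$ gives the following.

\begin{Cor}\label{cor:C}
Let $k$ be a field of characteristic $p>0$. For every $n\ge\max(5,2p)$,
\[
\ed_k(S_n)\ \le\ n-2-\lfloor\log_{2p}n\rfloor .
\]
In particular, $n-\ed_k(S_n)$ tends to infinity with $n$.
\end{Cor}

Already the case $j=3$ of Theorem~\ref{thm:B} shows that the formula $\ed_k(S_n)=n-3$ fails for all $n\ge2p^2+p+2$. We do not determine the exact value of $\ed_k(S_n)$, and our method gives nothing in characteristic $0$.

\smallskip
We now compare these results with earlier work. Edens and Reichstein \cite{ER} use the equations $a_1=a_2=0$. For suitable multiples $n$ of $p$ these can be solved and are preserved by affine changes of the unknown, which saves four parameters. We use instead a growing number of equations, whose degrees are powers of $p$, and we need no congruence condition on $n$.

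If auxiliary algebraic equations may be solved along the way, one obtains a different invariant, the resolvent degree. Reichstein and Scavia \cite{RS} recently bounded the resolvent degree of $S_n$ by $n-\sqrt n$. The resolvent degree is at most the essential dimension, so upper bounds of that kind do not apply to $\ed_k(S_n)$. The transformations in Theorem~\ref{thm:B} require no extension of the base field.

Several ingredients of the proof are classical. Tschirnhaus transformations of the form $g(t)/P'(t)$ go back to Hermite. Gaining one power of $p$ at a time recalls the contraction method of Davenport and Lewis \cite{DL} for diagonal $p$-adic forms. That method groups the variables into disjoint blocks, which cannot be done here because the Galois group permutes them. We multiply by polynomials in $t^{p^i}$ instead. To control this operation we use the rings of polynomials whose derivative is divisible by $p^i$. Such rings are familiar from the description of Witt vectors by de Rham cohomology \cite{IR}. The few properties we need are proved below.

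\smallskip
Section~\ref{sec:setup} fixes notation. Section~\ref{sec:three} illustrates the construction in characteristic $3$, where its first step can be checked by hand. Theorem~\ref{thm:A} is proved in Section~\ref{sec:traceless}, and Theorem~\ref{thm:B} and Corollary~\ref{cor:C} in Section~\ref{sec:normal}. Section~\ref{sec:dictionary} lists the first normal forms and two problems which remain open.

\section{Setup}\label{sec:setup}

\subsection{Tschirnhaus transformations}\label{ssec:tsch}

Let $L$ be an \'etale algebra of degree $n$ over a field $K$. For $x\in L$ we denote the characteristic polynomial of $x$ by
\[
T^n+a_1(x)T^{n-1}+\cdots+a_n(x),
\]
and its trace by $\tr(x)=-a_1(x)$. If $L=K[T]/(P)$ with $P$ monic, and $t$ is the class of $T$, then $P'(t)$ is invertible and Euler's formula holds (see \cite[Chapter III, \S6]{S}):
\begin{equation}\label{eq:euler}
\tr\bigl(t^m/P'(t)\bigr)=0,\qquad(0\le m\le n-2).
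\end{equation}
It follows from Lagrange interpolation of $T^m$ at the roots of $P$, by comparing the coefficients of $T^{n-1}$.

Let $k$ be a field and let $c_1,\ldots,c_n$ be indeterminates. The \emph{general extension} of degree $n$ over $k$ is $E/F$, where
\[
F=k(c_1,\ldots,c_n),\qquad E=F[T]/(T^n+c_1T^{n-1}+\cdots+c_n).
\]
It is a separable field extension whose Galois closure has group $S_n$. Since $S_{n-1}$ is a maximal subgroup of $S_n$, every $y\in E\setminus F$ generates $E$ over $F$. The integer $\ed_k(S_n)$ is the minimum, over all generators $y$, of the transcendence degree of $k(a_1(y),\ldots,a_n(y))$ over $k$. For the equivalence with the other usual definitions, see \cite{BR,BF,ER}.

Consider a monic polynomial $\Pi(Z;T)$ of degree $n$ in $T$, with coefficients in $\F_p[Z_1^{\pm1},\ldots,Z_r^{\pm1}]$. We call it a \emph{generic polynomial for $S_n$ with $r$ parameters} if every \'etale algebra of degree $n$ over every infinite field $K$ of characteristic $p$ is isomorphic to $K[T]/(\Pi(z;T))$ for some $z\in(K^\times)^r$. Applying this property to the general extension, we get
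\begin{equation}\label{eq:ed}
\ed_k(S_n)\le r
\end{equation}
for every field $k$ of characteristic $p$. The same specialization shows that $\Pi$ has Galois group $S_n$, so $\Pi$ is also generic in the sense of \cite{JLY,KM}.

\subsection{Witt vectors}\label{ssec:witt}

Our reference for the following facts is \cite[Chapter II, \S\S4--6]{S}. For every commutative ring $R$, the map $x\mapsto[x]$ from $R$ to $W(R)$ is multiplicative, and the ghost components
\[
(w_0,w_1,\ldots)\longmapsto w_0^{p^i}+p\,w_1^{p^{i-1}}+\cdots+p^iw_i,\qquad(i\ge0),
\]
are ring homomorphisms $W(R)\to R$. If $R$ is a perfect $\F_p$-algebra, then $p^jW(R)$ is the set of vectors whose first $j$ components vanish. In particular $W(R)/pW(R)=R$. If $K$ is a perfect field, then $W(K)$ is a discrete valuation ring with uniformizer $p$. Finally, in any commutative ring,
\begin{equation}\label{eq:power}
u\equiv v\pmod p\quad\Longrightarrow\quad u^{p^i}\equiv v^{p^i}\pmod{p^{i+1}} .
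\end{equation}

Let $L$ be an \'etale algebra over a perfect field $K$ of characteristic $p$. Then $L$ is perfect. For $\xi\in W(L)$ we define the \emph{Witt trace}
\[
\Tr(\xi):=\sum_{\sigma}W(\sigma)(\xi),
\]
where $\sigma$ runs over the homomorphisms of $K$-algebras $L\to\overline K$. This vector is fixed by the absolute Galois group of $K$, so it lies in $W(K)$. The map $\Tr:W(L)\to W(K)$ is $W(K)$-linear and reduces to $\tr$ modulo $p$. An element $x\in L$ is $j$-traceless if and only if $\Tr([x])\in p^jW(K)$.

\section{The case of $p=3$}\label{sec:three}

This section is only an illustration, and the later proofs do not depend on it. We take $K$ perfect of characteristic $3$, and $L=K[T]/(P)$ with $P$ monic and separable of degree $n$.

\subsection{Removing $a_1$ and $a_3$}

An element of $L$ is $2$-traceless if and only if $a_1=a_3=0$. For $u,v\in L$ of trace zero, Newton's formulas give
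\begin{equation}\label{eq:polar}
a_3(u+v)=a_3(u)+a_3(v)-\tr(u^2v)-\tr(uv^2).
\end{equation}
Assume $n\ge5$ and take $u=1/P'(t)$ and $v=t^3u$. By Eq.~\eqref{eq:euler} both have trace zero, and
\[
\tr(u^2v)=\tr(tu)^3=0,\qquad \tr(uv^2)=\tr(t^2u)^3=0 .
\]
So the cubic form $a_3$ is diagonal on the plane spanned by $u$ and $v$:
\[
a_3(\alpha u+\beta v)=\alpha^3a_3(u)+\beta^3a_3(v),\qquad(\alpha,\beta\in K).
\]
As $K$ is perfect of characteristic $3$, the right hand side is the cube of a linear form in $(\alpha,\beta)$. It therefore has a nontrivial zero, and $(\alpha+\beta t^3)/P'(t)$ is then $2$-traceless.

\subsection{Removing $a_9$}

By Example~\ref{ex:relations} below, a $2$-traceless element is $3$-traceless if and only if
\begin{equation}\label{eq:a9}
a_9=a_2a_7+a_4a_5-a_2^2a_5 .
\end{equation}
To solve this equation we need a plane of $2$-traceless elements on which the difference of the two sides is the ninth power of a linear form. For $n\ge23$, the construction of Section~\ref{sec:traceless} provides one. On the space of polynomials $f\in K[T^3]$ of degree at most $21$, the function $a_3(f(t)/P'(t))$ is the cube of a linear form $\Lambda$. The four equations
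\[
\Lambda(g_1)=\Lambda(T^3g_1)=\Lambda(T^6g_1)=\Lambda(T^9g_1)=0
\]
have a nonzero solution in the five-dimensional space of polynomials $g_1\in K[T^3]$ of degree at most $12$. The required plane consists of the elements
\[
(\alpha+\beta t^9)\,g_1(t)/P'(t),\qquad(\alpha,\beta\in K).
\]

\section{Traceless elements}\label{sec:traceless}

In this section $K$ is a perfect field of characteristic $p$, and $\OO:=W(K)$. We fix a monic separable polynomial $P\in K[T]$ of degree $n\ge2$, and we denote by $t$ the class of $T$ in $L:=K[T]/(P)$. The reduction modulo $p$ of $f\in\OO[T]$ is written $\bar f\in K[T]$.

\subsection{The rings $A_i$}

For $i\ge0$ put
\[
A_i:=\{f\in\OO[T]\mid f'\in p^i\OO[T]\}.
\]
By the Leibniz rule, $\OO[T]=A_0\supset A_1\supset A_2\supset\cdots$ is a chain of $\OO$-subalgebras.

\begin{Lem}\label{lem:A}
Let $i\ge1$.
\begin{enumerate}
\item If $f\in A_i$, then $\bar f\in K[T^{p^i}]$.
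\item If $f\in A_i$ and $\bar f=0$, then $f\in pA_{i-1}$.
\item For every $g\in K[T^{p^i}]$ there is $G\in A_i$ with $\bar G=g$, $\deg G=\deg g$, and
\[
G([t])\equiv[g(t)]\pmod{p^{i+1}W(L)}.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Write $f=\sum_mf_mT^m$. If $f\in A_i$, then $mf_m\in p^i\OO$ for all $m$. Hence $f_m\in p\OO$ whenever $p^i$ does not divide $m$. This proves (1).

If $f=pf_1$ belongs to $A_i$, then $pf_1'\in p^i\OO[T]$, so $f_1\in A_{i-1}$. This proves (2).

For (3), since $K$ is perfect we can write $g=h^{p^i}$ with $h\in K[T]$. Choose $H\in\OO[T]$ with $\bar H=h$ and $\deg H=\deg h$, and put $G:=H^{p^i}$. Then $\bar G=g$ and $\deg G=\deg g$. Since $G'=p^iH^{p^i-1}H'$, we have $G\in A_i$. The elements $H([t])$ and $[h(t)]$ of $W(L)$ both reduce to $h(t)$ modulo $p$. By Eq.~\eqref{eq:power}, their $p^i$-th powers $G([t])$ and $[g(t)]$ are congruent modulo $p^{i+1}$.
\end{proof}

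\subsection{Elements of type $(i,D)$}

The induction uses a stronger property than being $i$-traceless.

\begin{Def}
Let $i\ge1$ and $D\ge0$. An element $x\in L$ has \emph{type $(i,D)$} if
\[
\Tr\bigl([x]\,f([t])\bigr)\in p^i\OO,\qquad(f\in A_{i-1},\ \deg f\le D).
\]
\end{Def}

Taking $f=1$, we see that an element of type $(i,D)$ is $i$-traceless. It also has type $(i,D')$ for all $0\le D'\le D$.

\begin{Lem}\label{lem:start}
The element $1/P'(t)$ has type $(1,n-2)$.
\end{Lem}

\begin{proof}
Let $f\in\OO[T]$ have degree at most $n-2$. The reduction modulo $p$ of $\Tr([1/P'(t)]\,f([t]))$ is $\tr(\bar f(t)/P'(t))$, which is zero by Eq.~\eqref{eq:euler}.
\end{proof}

For an element of type $(i,D)$, the next $p$-adic digit of the trace is governed by a linear form over $K$.

\begin{Lem}\label{lem:linear}
Let $x\in L$ have type $(i,D)$, and let $V$ be the space of polynomials in $K[T^{p^i}]$ of degree at most $D$. There is a $K$-linear form $\Lambda:V\to K$ such that
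\begin{equation}\label{eq:Lambda}
\Lambda(\bar f)=p^{-i}\Tr\bigl([x]\,f([t])\bigr)\bmod p,\qquad(f\in A_i,\ \deg f\le D).
\end{equation}
\end{Lem}

\begin{proof}
Let $M$ be the $\OO$-module of all $f\in A_i$ of degree at most $D$. Since $A_i\subset A_{i-1}$, the right hand side of Eq.~\eqref{eq:Lambda} defines an $\OO$-linear map $\lambda:M\to K$. By parts (1) and (3) of Lemma~\ref{lem:A}, reduction modulo $p$ maps $M$ onto $V$.

Let $f\in M$ satisfy $\bar f=0$. By part (2) of Lemma~\ref{lem:A}, we have $f=pf_1$ with $f_1\in A_{i-1}$ and $\deg f_1\le D$. As $x$ has type $(i,D)$,
\[
\Tr\bigl([x]\,f([t])\bigr)=p\Tr\bigl([x]\,f_1([t])\bigr)\in p^{i+1}\OO .
\]
Thus $\lambda(f)=0$, and $\lambda$ factors through $V$.
\end{proof}

\begin{Prop}\label{prop:step}
Let $i\ge1$ and $e\ge0$, and let $x\in L$ have type $(i,(2e+1)p^i)$. There is a nonzero $g\in K[T^{p^i}]$ of degree at most $(e+1)p^i$ such that $x\,g(t)$ has type $(i+1,ep^i)$.
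\end{Prop}

\begin{proof}
Let $\Lambda$ be the linear form of Lemma~\ref{lem:linear} for $D=(2e+1)p^i$. The polynomials $g\in K[T^{p^i}]$ of degree at most $(e+1)p^i$ form a space of dimension $e+2$. It contains a nonzero solution of the $e+1$ homogeneous linear equations
\begin{equation}\label{eq:system}
\Lambda\bigl(T^{mp^i}g\bigr)=0,\qquad(0\le m\le e).
\end{equation}
Fix such a solution $g$, and let $G\in A_i$ be the lift given by part (3) of Lemma~\ref{lem:A}.

Let $f\in A_i$ have degree at most $ep^i$. Since Teichm\"uller representatives are multiplicative and $\Tr$ is $\OO$-linear,
\begin{equation}\label{eq:congr}
\Tr\bigl([x\,g(t)]\,f([t])\bigr)\equiv\Tr\bigl([x]\,(Gf)([t])\bigr)\pmod{p^{i+1}\OO}.
\end{equation}
The product $Gf$ lies in the ring $A_i$, has degree at most $D$, and reduces to $g\bar f$. By part (1) of Lemma~\ref{lem:A}, the polynomial $\bar f$ is a linear combination of the monomials $T^{mp^i}$ with $0\le m\le e$. So Eq.~\eqref{eq:system} gives $\Lambda(g\bar f)=0$. By Eq.~\eqref{eq:Lambda}, the right hand side of Eq.~\eqref{eq:congr} lies in $p^{i+1}\OO$. Hence so does the left hand side.
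\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

Define integers $D_j,D_{j-1},\ldots,D_1$ by
\[
D_j:=0,\qquad D_i:=2D_{i+1}+p^i,\qquad(1\le i<j).
\]
By descending induction, $p^i$ divides $D_i$. Moreover,
\[
D_1=\sum_{i=1}^{j-1}2^{i-1}p^i=N_j-2\le n-2 .
\]
By Lemma~\ref{lem:start}, the element $x^{(1)}:=1/P'(t)$ has type $(1,D_1)$.

Suppose that $1\le i<j$ and that $x^{(i)}$ has type $(i,D_i)$. For the integer $e=D_{i+1}/p^i$ we have $(2e+1)p^i=D_i$. Proposition~\ref{prop:step} gives a nonzero polynomial $g_i$ with
\[
\deg g_i\le D_{i+1}+p^i=D_i-D_{i+1},
\]
such that $x^{(i+1)}:=x^{(i)}g_i(t)$ has type $(i+1,D_{i+1})$.

Put $g:=g_1\cdots g_{j-1}$. This polynomial is nonzero, of degree at most $D_1-D_j=N_j-2$. The element $g(t)/P'(t)=x^{(j)}$ has type $(j,0)$, so it is $j$-traceless. \qed

\section{Normal forms}\label{sec:normal}

We fix $j\ge2$ and $n\ge\max(5,N_j)$, and we put
\[
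I:=\{1,\ldots,n\}\setminus\{1,p,\ldots,p^{j-1}\}.
\]
Since $p^{j-1}\le N_j-2$, the set $I$ has $n-j$ elements and contains $n$. We give the variable $a_m$ weight $m$.

\subsection{Statement of the theorem}

We first write Definition~\ref{def:traceless} in terms of coefficients.

\begin{Lem}\label{lem:coeff}
There are polynomials $\Phi_i\in\F_p[a_m\mid m\in I]$, for $0\le i<j$, with $\Phi_i$ homogeneous of weight $p^i$ (possibly zero), which have the following property. An element $x$ of an \'etale algebra of degree $n$ in characteristic $p$ is $j$-traceless if and only if
\begin{equation}\label{eq:Phi}
a_{p^i}(x)=\Phi_i\bigl((a_m(x))_{m\in I}\bigr),\qquad(0\le i<j).
\end{equation}
\end{Lem}

\begin{proof}
Let $X_1,\ldots,X_n$ be indeterminates over $\Z$. Write
\[
\prod_l(T-X_l)=T^n+a_1T^{n-1}+\cdots+a_n,\qquad s_m=\sum_lX_l^m,
\]
and let $\sum_l[X_l]=(w_0,w_1,\ldots)$ in $W(\Z[X_1,\ldots,X_n])$. Taking ghost components, we obtain
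\begin{equation}\label{eq:ghost}
w_0^{p^i}+p\,w_1^{p^{i-1}}+\cdots+p^iw_i=s_{p^i}.
\end{equation}
By induction, $w_i$ is symmetric and homogeneous of degree $p^i$. So it is an element of $\Z[a_1,\ldots,a_n]$ of weight $p^i$.

For $m\le n$, Newton's formulas show that $s_m+ma_m$ is a polynomial in $a_1,\ldots,a_{m-1}$. For reasons of weight, $w_0,\ldots,w_{i-1}$ do not involve $a_{p^i}$. Comparing the coefficients of $a_{p^i}$ in Eq.~\eqref{eq:ghost}, we get
\[
w_i+a_{p^i}\in\Z[a_m\mid m<p^i],\qquad(0\le i<j).
\]
Modulo $p$, the equations $w_0=\cdots=w_{j-1}=0$ can therefore be solved successively for $a_1,a_p,\ldots,a_{p^{j-1}}$. This gives the $\Phi_i$.
\end{proof}

\begin{example}\label{ex:relations}
Recall that $\sum_{m\ge1}s_mU^m/m=-\log(1+a_1U+\cdots+a_nU^n)$.

If $p=2$, then $\Phi_0=\Phi_1=\Phi_2=0$, because there is no monomial of weight $1$, $2$ or $4$ in $a_3,a_5,a_6,\ldots$. Setting $a_1=a_2=a_4=0$ in Eq.~\eqref{eq:ghost} gives $w_3=s_8/8=-a_8+a_3a_5$. Hence $\Phi_3=a_3a_5$.

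If $p=3$, then similarly $\Phi_0=\Phi_1=0$. Setting $a_1=a_3=0$ gives $w_2=s_9/9$, and $\Phi_2=a_2a_7+a_4a_5-a_2^2a_5$.
\end{example}

\begin{Thm}\label{thm:precise}
For some $r\le n-j-1$ there is a generic polynomial for $S_n$,
\[
\Pi(Z;T)=T^n+B_1T^{n-1}+\cdots+B_n,\qquad B_m\in\F_p[Z_1^{\pm1},\ldots,Z_r^{\pm1}],
\]
in which each $B_m$ with $m\in I$ is zero or a Laurent monomial, and
\begin{equation}\label{eq:B}
B_{p^i}=\Phi_i\bigl((B_m)_{m\in I}\bigr),\qquad(0\le i<j).
\end{equation}
\end{Thm}

For the proof, let $E/F$ be the general extension of degree $n$ over $\F_p$. We write $P=T^n+c_1T^{n-1}+\cdots+c_n$ and $E=F(t)$, where $P(t)=0$.

\subsection{Descent from the perfect closure}

\begin{Prop}\label{prop:generator}
The extension $E/F$ is generated by a $j$-traceless element.
\end{Prop}

\begin{proof}
Let $K$ be the perfect closure of $F$. Since $E/F$ is separable and $K/F$ is purely inseparable, $L:=E\otimes_FK=K[T]/(P)$ is a field. By Theorem~\ref{thm:A}, there is a nonzero $g\in K[T]$ of degree at most $N_j-2$ such that $x:=g(t)/P'(t)$ is $j$-traceless. As $\deg g<n$, we have $x\ne0$.

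We claim that $x\notin K$. Suppose on the contrary that $x\in K$. Then $\Tr([x])=n[x]$, and $[x]$ is a unit of $W(K)$, so $p^j$ divides $n$. It follows that the leading term of $P'$ is $-c_1T^{n-2}$. The polynomials $g$ and $xP'$ have degree less than $n$ and agree at $t$, so they are equal. Hence $n-2=\deg g\le N_j-2$, and therefore $n=N_j$. But $N_j\equiv2\pmod p$, which forces $p=2$. In that case $N_2=4<5$, while $N_j\equiv4\pmod 8$ is not divisible by $2^j$ for $j\ge3$. This contradiction proves the claim.

Write $x=\sum_{m<n}\xi_mt^m$ with $\xi_m\in K$, and choose a power $q$ of $p$ such that all the $\xi_m^q$ lie in $F$. Then $y:=x^q$ lies in $E$. If $y$ belonged to $F$, its unique $q$-th root $x$ would belong to $K$. So $y\notin F$, and $y$ generates $E$ by \S\ref{ssec:tsch}. Finally $a_m(y)=a_m(x)^q$ for all $m$. Since the equations~\eqref{eq:Phi} have coefficients in $\F_p$, the element $y$ is $j$-traceless.
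\end{proof}

\subsection{Rescaling}\label{ssec:rescale}

Let $y$ be a $j$-traceless generator of $E/F$. Put
\[
b_m:=a_m(y),\qquad S:=\{m\in I\mid b_m\ne0\}.
\]
Since $y\ne0$, we have $n\in S$.

\begin{Lem}\label{lem:gcd}
The greatest common divisor $d$ of the elements of $S$ is $1$.
\end{Lem}

\begin{proof}
By Eq.~\eqref{eq:Phi} and the homogeneity of the $\Phi_i$, we have $b_m=0$ for every $m\in\{1,\ldots,n\}$ not divisible by $d$. Since $d$ divides $n$, the minimal polynomial of $y$ is a polynomial in $T^d$. If $d>1$, then $y^d$ has degree at most $n/d<n$ over $F$, so $y^d\in F$ by \S\ref{ssec:tsch}. The Galois closure of $E=F(y)$ then has a solvable Galois group. This is impossible, because that group is $S_n$ and $n\ge5$.
\end{proof}

Put $r:=|S|-1\le n-j-1$. By Lemma~\ref{lem:gcd}, there is an integer matrix $(u_{m,l})_{m\in S,\,0\le l\le r}$ of determinant $\pm1$ with $u_{m,0}=m$ for all $m\in S$. The monomial map $(F^\times)^{r+1}\to(F^\times)^S$ defined by this matrix is bijective. So there are $z_0,\ldots,z_r\in F^\times$ such that
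\[
b_m=z_0^m\prod_{l=1}^rz_l^{u_{m,l}},\qquad(m\in S).
\]
Define
\[
B_m:=\prod_{l=1}^rZ_l^{u_{m,l}}\quad(m\in S),\qquad B_m:=0\quad(m\in I\setminus S),
\]
and define the remaining coefficients by Eq.~\eqref{eq:B}. Let $\Pi(Z;T)$ be the resulting polynomial, and put $z:=(z_1,\ldots,z_r)$.

We have $a_m(y/z_0)=z_0^{-m}b_m$. For $m\in I$ this equals $B_m(z)$ by construction. For $m\notin I$ it equals $B_m(z)$ by Eq.~\eqref{eq:Phi} and the homogeneity of the $\Phi_i$. Hence $\Pi(z;T)$ is the minimal polynomial of the generator $y/z_0$ of $E/F$.

\subsection{Proof of Theorem~\ref{thm:precise}}

It remains to show that the polynomial $\Pi$ of \S\ref{ssec:rescale} is generic. Write $y/z_0=\psi(t)$ with $\psi\in F[T]$. Choose a nonzero $\Delta\in\F_p[c_1,\ldots,c_n]$, divisible by the discriminant of $P$, such that the ring $R:=\F_p[c_1,\ldots,c_n][\Delta^{-1}]$ has the following properties:
\begin{itemize}
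\item the coefficients of $\psi$ lie in $R$, and $z_1,\ldots,z_r$ are units of $R$;
\item the determinant of $1,\psi(t),\ldots,\psi(t)^{n-1}$ in the basis $1,t,\ldots,t^{n-1}$ is a unit of $R$.
\end{itemize}
This is possible because that determinant is a nonzero element of $F$. Then $T\mapsto\psi(t)$ defines an isomorphism
\begin{equation}\label{eq:iso}
R[T]/(\Pi(z;T))\ \simeq\ R[T]/(P).
\end{equation}

Let $L$ be an \'etale algebra of degree $n$ over an infinite field $K$ of characteristic $p$. The polynomial map $x\mapsto(a_1(x),\ldots,a_n(x))$ from $L$ to $K^n$ becomes surjective over $\overline K$. So $\Delta(a_1(x),\ldots,a_n(x))$ is a nonzero polynomial in the coordinates of $x$. Since $K$ is infinite, it is nonzero at some $x\in L$. The characteristic polynomial of this $x$ is separable, so $x$ generates $L$. The assignment $c_m\mapsto a_m(x)$ extends to a homomorphism $\rho:R\to K$. Base change of Eq.~\eqref{eq:iso} along $\rho$ gives
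\[
K[T]/(\Pi(\rho(z);T))\simeq L,\qquad \rho(z)\in(K^\times)^r .
\]
This completes the proof. \qed

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Part (ii) is contained in Theorem~\ref{thm:precise}, and part (iii) follows from it by Eq.~\eqref{eq:ed}. By Eq.~\eqref{eq:B} and Lemma~\ref{lem:coeff}, the class of $T$ in any \'etale algebra of the form $K[T]/(\Pi(z;T))$ is $j$-traceless. This gives part (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
We have $N_j\le(2p)^{j-1}$ for all $j\ge2$. Indeed $N_2=p+2\le2p$, and by induction
\[
N_{j+1}=N_j+p\,(2p)^{j-1}\le(1+p)(2p)^{j-1}\le(2p)^j .
\]
If $n\ge\max(5,2p)$, then $j:=1+\lfloor\log_{2p}n\rfloor$ satisfies $j\ge2$ and $N_j\le n$. Now apply Theorem~\ref{thm:B}~(iii).
\end{proof}

\section{Witt traces and coefficients: a dictionary}\label{sec:dictionary}

Table~\ref{table} combines Theorem~\ref{thm:B} with Example~\ref{ex:relations}. In each row, every \'etale algebra of the indicated degree over an infinite field of characteristic $p$ has a generator whose coefficients satisfy the stated relations.

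\begin{table}[ht]
\begin{center}
\begin{tabular}{c|c|l|l|c}
$p$ & $j$ & Degree & Relations & Bound for $\ed_k(S_n)$\\
\hline
$2$ & $2$ & $n\ge5$ & $a_1=a_2=0$ & $n-3$\\
$2$ & $3$ & $n\ge12$ & $a_1=a_2=a_4=0$ & $n-4$\\
$2$ & $4$ & $n\ge44$ & $a_1=a_2=a_4=0,\ a_8=a_3a_5$ & $n-5$\\
\hline
$3$ & $2$ & $n\ge5$ & $a_1=a_3=0$ & $n-3$\\
$3$ & $3$ & $n\ge23$ & $a_1=a_3=0$ and Eq.~\eqref{eq:a9} & $n-4$
\end{tabular}
\end{center}
\caption{The first normal forms}
\label{table}
\end{table}

The relations $a_1=a_3=0$ are those of the theorems of Hermite and Joubert for $n=5$ and $n=6$ (see \cite{K}). In characteristic $0$, Reichstein \cite{R} proved that they cannot be achieved for the general polynomial when $n$ is a power of $3$. So these normal forms are in general specific to characteristic $p$.

Two problems remain open. The first concerns the threshold $N_j$, which we do not claim to be optimal. The last of our equations has degree $p^{j-1}$, whereas $N_j$ has order $(2p)^{j-1}$. The additional factor arises because each use of Proposition~\ref{prop:step} consumes about half of the available degrees. One may ask whether a threshold of order $p^{j-1}$ suffices. The second is the true order of $n-\ed_k(S_n)$. In odd characteristic $p$, we now know that for large $n$ it lies between $\log_{2p}n$ and $\lceil n/2\rceil$.

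\end{document}
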